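# The Dirichlet spectrum of a round disc among Riemannian manifolds with convex boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $B$ be a Euclidean disc, a hyperbolic disc, or a spherical cap smaller than a hemisphere. We prove that a compact connected Riemannian manifold with strictly convex boundary and with the Dirichlet spectrum of $B$ is isometric to $B$. Nothing is assumed about its interior curvature, its symmetries or its length spectrum. The proof splits the logarithm of the determinant of the Laplacian into an energy, which $B$ minimizes, and the total geodesic curvature of the boundary, which we bound from below using the singularities of the wave trace. We also show that the Dirichlet and Neumann spectra together determine every geodesic disc of constant curvature, with no convexity assumption.

## 1. Introduction

We consider the question whether a round disc is determined by its Dirichlet eigenvalues when the competitors carry arbitrary Riemannian metrics. By a *round disc* we mean a closed geodesic disc $B$ in the Euclidean plane, a hyperbolic plane or a round sphere, with radius less than the diameter in the last case. Its boundary has constant geodesic curvature $\kappa_0$, which is positive unless $B$ contains a hemisphere. Manifolds are compact, connected and smooth up to the boundary, and eigenvalues are counted with multiplicity.

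Two neighboring questions have classical answers. Among *plane domains* the Euclidean disc is spectrally determined, since the heat trace gives area and perimeter and the isoperimetric inequality applies (Kac [K66]). Among *closed* surfaces the round sphere is spectrally determined, since the heat trace gives the integrals of $1$, $K$ and $K^2$, where $K$ is the Gauss curvature. See [DH13] for a survey of such uniqueness results.

Both arguments fail for a Riemannian surface $M$ with boundary. Its area $A$ and boundary length $L$ are subject to no inequality, and the heat coefficient containing $\int K^2$ also contains boundary integrals of indefinite sign [BG90]. To our knowledge it has not been known whether the Euclidean disc is spectrally determined even among the metrics close to the flat one.

A further invariant is the determinant of the Dirichlet Laplacian. For the metric $e^{2\varphi}|dz|^2$ on the unit disc $D$, the formula of Polyakov [P81] and Alvarez [A83] reads
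$$
-12\pi\log\det\Delta_{\rm D}=E+3T+\text{const},\tag{1.1}
$$
where, with $\kappa$ denoting the geodesic curvature of the boundary,
$$
E=\int_D|\nabla\varphi|^2\,dx+2\int_{\partial D}\varphi\,d\theta,\qquad T=\int_{\partial M}\kappa\,ds.\tag{1.2}
$$
Osgood, Phillips and Sarnak [OPS88] deduced that the flat disc maximizes the determinant for given $L$ *under the side condition* $T\ge2\pi$. Some such condition is necessary. The difficulty for the inverse problem is that $T$ is not known to be a spectral invariant: the heat trace yields $T+\int K$, which is just $2\pi$.

We obtain the missing lower bound on $T$ from the quantity $I=\int_{\partial M}\kappa^{2/3}ds$, which governs the lengths of billiard trajectories near a strictly convex boundary. Marvizi and Melrose [MM82] showed that $I$ is a spectral invariant of strictly convex plane domains satisfying a non-coincidence condition on their length spectrum. Zhou [Z26] has recently removed that condition for plane domains. In our setting there may also be interior closed geodesics, of arbitrary degeneracy. We give a direct comparison with the round disc, in which Yomdin's quantitative Sard theorem [Y83] disposes of all the unwanted trajectories. The result is as follows.

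**Theorem 1.1.** *Let $B$ be a round disc with $\kappa_0>0$, and let $M$ be a Riemannian manifold with the same Dirichlet spectrum. Then $M$ is diffeomorphic to a disc. If the geodesic curvature of $\partial M$ has no zeros, in particular if $\partial M$ is strictly convex, then $M$ is isometric to $B$.*

The hypothesis concerns only the first jet of the metric along the boundary. It follows that $B$ is determined by its spectrum in a $C^1$-neighborhood of its metric, and that it has no nontrivial isospectral deformations (Corollary 6.2).

For the flat disc the theorem is a statement about inhomogeneous membranes. Conformal automorphisms of $D$ produce densities with the same frequencies as the constant density, cf. Gottlieb [G04]. Under an open condition at the rim there are no others.

**Corollary 1.2.** *Let $\varrho\in C^\infty(\overline D)$ be positive, with $\partial_r\varrho+2\varrho$ nowhere zero on $\partial D$. If the problem*
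$$-(\partial_1^2+\partial_2^2)u=\lambda\varrho u,\qquad u|_{\partial D}=0,$$
*has the same eigenvalues as for $\varrho\equiv1$, then $\varrho=|m'|^2$ for a Möbius automorphism $m$ of $D$.*

With two spectra no hypothesis on the boundary is needed.

**Theorem 1.3.** *Let $B$ be any round disc. A Riemannian manifold with the same Dirichlet spectrum and the same Neumann spectrum as $B$ is isometric to $B$.*

**Remark 1.4.** We have not been able to remove the hypothesis on $\kappa$ from Theorem 1.1. Our results show that a counterexample to the unrestricted statement would have $T(M)<T(B)$ and a boundary point where $\kappa=0$. The description of the trajectories in Section 4.b breaks down near such a point.

*Plan of the paper:* In Section 2 we extract (1.1) and its Neumann analogue from the heat trace expansion. Section 3 starts with the flat case as an example and then shows that round discs minimize $E$ for given area and boundary length. Section 4 divides the closed billiard trajectories into two classes and describes the lengths in each. In Section 5 this is combined with the wave trace to estimate $T$. The proofs are completed in Section 6. The Appendix lists the formulas for round discs that we use.

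## 2. The heat trace and the determinants

### 2.a The heat trace

Let $M$ be a surface with boundary and $\Delta\ge0$ its Dirichlet or Neumann Laplacian. Put $\sigma=1$ in the first case and $\sigma=-1$ in the second. For $f\in C^\infty(M)$ one has, as $t\to0+$ (see [BG90]),
$$
\operatorname{Tr}(fe^{-t\Delta})=\frac1{4\pi t}\int_Mf\,dA-\frac{\sigma}{8\sqrt{\pi t}}\int_{\partial M}f\,ds+a(f)+O(t^{1/2}),\tag{2.1}
$$
$$
a(f)=\frac1{12\pi}\Big(\int_MfK\,dA+\int_{\partial M}f\kappa\,ds\Big)+\frac{\sigma}{8\pi}\int_{\partial M}\partial_nf\,ds.\tag{2.2}
$$
Here $n$ is the outward unit normal, and $\kappa=1$ for the unit disc.

**Lemma 2.1.** *A manifold $M$ with the Dirichlet spectrum of a round disc $B$ is isometric to $(\overline D,e^{2\varphi}|dz|^2)$ for some $\varphi\in C^\infty(\overline D)$. It has the same area and boundary length as $B$.*

*Proof.* Weyl's law gives $\dim M=2$. Taking $f=1$ in (2.1) determines $A$, $L$ and $a(1)=\chi(M)/6$. A connected surface with nonempty boundary and $\chi=1$ is a disc. The uniformization theorem, with regularity up to the boundary, provides $\varphi$. ∎

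### 2.b The determinants

Let $\zeta(s)=\sum\lambda_j^{-s}$, summed over the nonzero eigenvalues, and set $\log\det\Delta=-\zeta'(0)$. The following formulas are known, cf. [A83], [OPS88]. We recall their derivation because the sign of the boundary term is decisive.

**Proposition 2.2.** *There are universal constants $c_{\rm D},c_{\rm N}$ such that, for every smooth metric $e^{2\varphi}|dz|^2$ on $\overline D$,*
$$
\begin{aligned}
-12\pi\log\det\Delta_{\rm D}&=E+3T+c_{\rm D},\\
-12\pi\log\big(A^{-1}\det\Delta_{\rm N}\big)&=E-3T+c_{\rm N}.
\end{aligned}\tag{2.3}
$$

*Proof.* Consider the metrics $e^{2u\varphi}|dz|^2$, $0\le u\le1$. Their Laplacians are $\Delta_u=e^{-2u\varphi}\Delta_0$, with a boundary condition independent of $u$. Hence
$$\partial_u\zeta_u(s)=2s\operatorname{Tr}(\varphi\Delta_u^{-s}),$$
where $\Delta_u^{-s}$ is taken to be zero on the kernel. Let $\Pi_u$ be the orthogonal projection onto the kernel. The Mellin transform of (2.1) gives
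$$
\partial_u\log\det\Delta_u=-2\operatorname{Res}_{s=0}\Gamma(s)\operatorname{Tr}(\varphi\Delta_u^{-s})=-2a_u(\varphi)+2\operatorname{Tr}(\varphi\Pi_u).\tag{2.4}
$$
The last term is $0$ in the Dirichlet case and $\partial_u\log A_u$ in the Neumann case.

We have
$$K_u\,dA_u=-u(\partial_1^2+\partial_2^2)\varphi\,dx,\qquad \kappa_u\,ds_u=(1+u\partial_r\varphi)\,d\theta,$$
and $\partial_n\varphi\,ds_u=\partial_r\varphi\,d\theta$. By Green's formula,
$$
a_u(\varphi)=\frac1{12\pi}\Big(u\int_D|\nabla\varphi|^2dx+\int_{\partial D}\varphi\,d\theta\Big)+\frac\sigma{8\pi}\int_{\partial D}\partial_r\varphi\,d\theta .
$$
The last integral equals $T-2\pi$. Integrating (2.4) over $u$ gives (2.3). ∎

In particular, $E$ depends only on the isometry class of the surface. We write $E(M)$ or $E(\varphi)$, as convenient.

## 3. The energy term

**Example 3.1.** The strategy is easiest to see when $B$ is the flat unit disc, so that $E(B)=0$ and $T(B)=2\pi$. Let $\bar\varphi$ be the mean of $\varphi$ over $\partial D$. The Lebedev–Milin inequality states that
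$$
\log\Big(\frac1{2\pi}\int_{\partial D}e^\varphi d\theta\Big)\le\bar\varphi+\frac1{4\pi}\int_D|\nabla\varphi|^2dx .
$$
For a surface $M$ isospectral to $B$, the left side is $\log(L/2\pi)=0$, so $E(M)\ge0$. By (2.3),
$$E(M)+3\,(T(M)-2\pi)=0.$$
If $T(M)\ge2\pi$, both terms vanish, and the case of equality shows that $M$ is the flat disc. This much is the argument of [OPS88].

To obtain $T(M)\ge 2\pi$, we use that the wave trace of $B$ is singular at most of the perimeters
$$2q\sin(\pi/q)=2\pi-\frac{(2\pi)^3}{24q^2}+O(q^{-4})$$
of the inscribed regular polygons. The surface $M$ must have enough closed trajectories to account for these singularities. For strictly convex $\partial M$ this will force $I\ge2\pi$, and Hölder's inequality then gives $T\ge2\pi$.

For curved discs we must constrain the area as well as the boundary length. We follow the variational method of [OPS88]. It rests on an improved Lebedev–Milin inequality proved there (see also [CH22, Theorem 6.1]): if $\varphi\in H^1(D)$ and $\int_{\partial D}e^{\varphi}e^{i\theta}d\theta=0$, then
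$$
\log\Big(\frac1{2\pi}\int_{\partial D}e^\varphi d\theta\Big)\le\bar\varphi+\frac1{8\pi}\int_D|\nabla\varphi|^2dx .\tag{3.1}
$$

**Proposition 3.2.** *Let $M$ be a Riemannian disc, and let $B$ be a round disc with the same area and boundary length. Then $E(M)\ge E(B)$, with equality only if $M$ is isometric to $B$.*

*Proof.* We minimize $E$ on
$$
\mathcal C=\Big\{\varphi\in H^1(D):\ \int_De^{2\varphi}dx=A,\ \int_{\partial D}e^\varphi d\theta=L\Big\}.
$$
It suffices to show that a minimizer exists and that every minimizer defines a smooth metric isometric to $B$. By the Moser–Trudinger inequality and its trace version, $e^{2\varphi}$ and $e^\varphi|_{\partial D}$ are bounded in every $L^p$, $p<\infty$, when $\varphi$ is bounded in $H^1$. The two constraints are therefore $C^1$ and weakly sequentially continuous.

*Normalization.* For a Möbius automorphism $m$ of $D$, put $\varphi_m=\varphi\circ m+\log|m'|$. This operation preserves $\mathcal C$. It preserves $E$ for smooth $\varphi$ by Proposition 2.2, and hence on $H^1$ by density. If $m^{-1}(z)=(z+b)/(1+\bar bz)$, then
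$$
\frac1L\int_{\partial D}e^{\varphi_m}e^{i\theta}d\theta=\frac1L\int_{\partial D}\frac{z+b}{1+\bar bz}\,e^{\varphi(z)}|dz| .
$$
By dominated convergence, the right side extends continuously to $b\in\overline D$ and equals $b$ for $|b|=1$. It therefore vanishes for some $b\in D$. So we may choose a minimizing sequence to which (3.1) applies.

*Existence.* For its members, (3.1) and Jensen's inequality give
$$
E(\varphi)=\|\nabla\varphi\|^2+4\pi\bar\varphi\ge\tfrac12\|\nabla\varphi\|^2+4\pi\log\frac L{2\pi},
\qquad
0\le\log\frac L{2\pi}-\bar\varphi\le\frac{\|\nabla\varphi\|^2}{8\pi}.
$$
The sequence is thus bounded in $H^1$, and a weak limit $\varphi$ is a minimizer.

*Regularity.* At any minimizer the differentials of the two constraints are linearly independent: both are nonzero, and only the second vanishes on $C_0^\infty(D)$. Hence there are real Lagrange multipliers $K$ and $k$ such that, weakly,
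$$
-(\partial_1^2+\partial_2^2)\varphi=Ke^{2\varphi}\ \text{ in }D,\qquad \partial_r\varphi+1=ke^\varphi\ \text{ on }\partial D.
$$
The right sides lie in every $L^p$, $p<\infty$, so $\varphi$ is Hölder continuous on $\overline D$. Repeated application of the Schauder estimates for the Neumann problem gives $\varphi\in C^\infty(\overline D)$. The metric has constant curvature $K$, and its boundary has constant geodesic curvature $k$.

*Identification.* Realize the complete simply connected surface $S_K$ of curvature $K$ conformally as the Riemann sphere, the plane or a disc. Its curves of constant geodesic curvature are then arcs of circles of the Riemann sphere.

Since $\overline D$ is simply connected, there is an orientation-preserving isometric immersion $F:\overline D\to S_K$. It is holomorphic, has no critical point in $\overline D$, and maps $\partial D$ onto a circle. By Schwarz reflection it extends to a holomorphic self-map of the Riemann sphere without critical points, that is, to a Möbius transformation. Thus $F$ is an isometry onto a round disc in $S_K$. By (A.1), a round disc is determined by $A$ and $L$, so this disc is isometric to $B$. ∎

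## 4. The lengths of the closed trajectories

In this section $M$ is a Riemannian disc with boundary length $L$, and $\kappa$ has no zeros. We extend $M$ to a closed Riemannian surface $\widetilde M$.

A *billiard trajectory* is a piecewise geodesic in $M$ that is reflected, by the law of equal angles, where it meets $\partial M$ transversally. If $\kappa<0$ it may also touch $\partial M$ tangentially, and is then not deflected. A *chord* is the segment between two consecutive reflections. Let $\Lambda(M)$ be the set of lengths in $(0,L]$ of closed trajectories. Iterates and closed geodesics without reflections are included.

For a small $\delta>0$, to be fixed in Section 4.b, we write
$$
\Lambda(M)=\Lambda'(M)\cup\Lambda''(M).
$$
Here $\Lambda'$ comes from the trajectories having a chord shorter than $\delta$, and $\Lambda''$ comes from all the others.

### 4.a Trajectories without short chords

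Call a bounded subset of $\mathbb R$ *thin* if, for every $\alpha>0$, it can be covered by $O(\varepsilon^{-\alpha})$ intervals of length $\varepsilon$ as $\varepsilon\to0$. Closures and finite unions of thin sets are thin.

We use the following case of Yomdin's theorem [Y83]: *the critical values of a real $C^k$ function on a closed ball in $\mathbb R^d$ can be covered by $O(\varepsilon^{-d/k})$ intervals of length $\varepsilon$.* Consequently, a $C^\infty$ function on a manifold maps each compact set of critical points to a thin set.

**Proposition 4.1.** *For every $\delta>0$, the set $\Lambda''(M)$ is thin.*

*Proof.* Fix $r>0$ smaller than $\delta$ and than one quarter of the injectivity radius of $\widetilde M$. A trajectory contributing to $\Lambda''$ can be cut, at points $P_1,\dots,P_N$ that include all its reflection points, into geodesic segments with lengths in $[r,2r]$. Then $N\le L/r$.

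Put $X_i=\partial M$ if $P_i$ is a reflection point, and $X_i=\widetilde M$ otherwise. On $X_1\times\dots\times X_N$ consider
$$
f(p_1,\dots,p_N)=\sum_{i=1}^N\operatorname{dist}_{\widetilde M}(p_i,p_{i+1}),\qquad p_{N+1}=p_1.
$$
This function is smooth near the compact set where all the summands lie in $[r,2r]$. By the first variation formula and the reflection law, $(P_1,\dots,P_N)$ is a critical point in that set. The critical value is the length of the trajectory. Only finitely many products $X_1\times\dots\times X_N$ occur, so $\Lambda''$ lies in a finite union of thin sets. ∎

### 4.b Trajectories with a short chord

Let $\rho$ be the distance to $\partial M$. Along a unit speed geodesic in a collar of the boundary,
$$
\ddot\rho=-\tilde\kappa\,(1-\dot\rho^2),\tag{4.1}
$$
where $\tilde\kappa$ is the geodesic curvature of the level curve of $\rho$. We take the collar so narrow that $\tilde\kappa$ has the sign of $\kappa$ and is bounded away from zero.

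Suppose first that $\kappa<0$. After a reflection $\dot\rho>0$, and by (4.1) this persists until the trajectory leaves the collar. Choosing $\delta$ less than the width of the collar, we get
$$
\Lambda'(M)=\emptyset\qquad\text{if }\kappa<0.\tag{4.2}
$$

For the rest of the section let $\kappa>0$. Then (4.1) has two consequences.

- A short chord of length $l$ makes angles $O(l)$ with the boundary at both ends, since $\dot\rho$ vanishes somewhere on it.
- A chord starting at a small angle $\vartheta$ has length comparable to $\vartheta$, since $\ddot\rho$ stays between two negative constants along it.

A reflection preserves the angle and the tangential velocity. Thus *a sufficiently short chord is followed by a chord of comparable length, which advances along the boundary in the same direction.*

Parametrize the boundary by arclength as $\gamma(s)$, and introduce Lazutkin's coordinate [L73]
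$$
x(s)=\int_0^s\kappa^{2/3}\,ds,\qquad x(s+L)=x(s)+I.
$$
For $s'$ near $s$, write $x=x(s)$, $x'=x(s')$, and put
$$
H(x,x')=(s'-s)-\operatorname{sgn}(s'-s)\operatorname{dist}_{\widetilde M}(\gamma(s),\gamma(s')).
$$

**Lemma 4.2.** *With $y=x'-x$, one has*
$$
H(x,x')=\frac{y^3}{24}+y^5R\Big(\frac{x+x'}2,\,y\Big),\tag{4.3}
$$
*where $R$ is smooth for small $y$ and $I$-periodic in its first argument.*

*Proof.* Let $h=s'-s$. The squared distance is smooth and symmetric near the diagonal. It equals $h^2G$, with $G$ smooth and $G=1$ on the diagonal. Hence $H=h-h\sqrt G$ is smooth and antisymmetric.

In normal coordinates at $\gamma(s)$, with unit tangent $e_1$ and inward normal $e_2$,
$$
\gamma(s+h)=he_1+\tfrac12\kappa h^2e_2+\tfrac16h^3(\kappa'e_2-\kappa^2e_1)+O(h^4).
$$
The Gauss curvature does not enter at this order. Indeed, rays from the origin are geodesics, so the Christoffel term $\Gamma(\dot\gamma,\dot\gamma)$ is $O(h^2)$. Taking the norm gives
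$$H=\frac{\kappa^2h^3}{24}+O(h^4)=\frac{y^3}{24}+O(y^4).$$
For fixed $(x+x')/2$ the function $H$ is odd in $y$. So there is no term of order four, and Taylor's formula gives (4.3). ∎

The next statement is a Riemannian version of the first term of the expansion in [MM82]. We need it for all closed trajectories with a short chord.

**Proposition 4.3.** *There is a constant $C$ with the following property. Given $q_0$, one can choose $\delta$ so small that every closed trajectory of length $\ell\le L$ with a chord shorter than $\delta$ goes once around the boundary, has $q\ge q_0$ reflections, and satisfies*
$$
\Big|\,L-\ell-\frac{I^3}{24q^2}\Big|\le\frac C{q^4}.\tag{4.4}
$$

*Proof.* Start at the short chord and orient the trajectory so that $x$ increases. Let $x_0,x_1,\dots$ be the lifted coordinates of the reflection points, and let $y_i=x_i-x_{i-1}$. As long as the chords are short, their lengths are comparable to the $y_i$, and the reflection law reads
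$$
\partial_2H(x_{i-1},x_i)+\partial_1H(x_i,x_{i+1})=0 .
$$
By (4.3) this gives $y_{i+1}^2-y_i^2=O(y_i^4+y_{i+1}^4)$. Since consecutive short chords are comparable, there are $\eta,C_1>0$ such that
$$
\Big|\frac1{y_{i+1}}-\frac1{y_i}\Big|\le C_1y_i\qquad\text{whenever }0<y_i\le\eta.\tag{4.5}
$$

The total length is at most $L$. Hence the sum of $C_1y_i$ over the chords in one period with $y_i\le\eta$ is at most a constant $C_2$, independent of $\delta$. Take $\delta$ so small that $1/y_1\ge1/\eta+3C_2$. Induction with (4.5) then shows that all $q$ chords satisfy
$$
y_i\le\eta,\qquad |1/y_i-1/y_1|\le C_2 .\tag{4.6}
$$
In particular $y_i\le2y_j$ for all $i,j$, so all chords are $O(\delta)$.

For small $\delta$, each chord is longer than two thirds of the boundary arc it spans. Since $\ell\le L$, the trajectory goes around exactly once, and $\sum y_i=I$. This also gives $q\ge q_0$ for small $\delta$.

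The number $I/q$ lies between the smallest and the largest $y_i$. Thus (4.6) gives $1/y_i=q/I+O(1)$, and hence
$$y_i=I/q+\epsilon_i,\qquad \epsilon_i=O(q^{-2}),\qquad \sum\epsilon_i=0.$$
Using (4.3) once more, we obtain
$$
L-\ell=\sum_{i=1}^qH(x_{i-1},x_i)
=\frac1{24}\Big(\frac{I^3}{q^2}+\frac{3I}q\sum\epsilon_i^2+\sum\epsilon_i^3\Big)+O(q^{-4})
=\frac{I^3}{24q^2}+O(q^{-4}).
$$
All constants are independent of $\delta$. ∎

We now fix $q_0$, and accordingly $\delta$, so that the closed intervals of values of $\ell$ defined by (4.4) for $q\ge q_0$ are pairwise disjoint, and so that $Cq^{-4}\le I^3/(48q^2)$ for these $q$. This is possible because consecutive centers are at distance comparable to $q^{-3}$. The intervals accumulate only at $L$. Hence every point of $\overline{\Lambda'(M)}$ other than $L$ satisfies (4.4) for some $q\ge q_0$.

## 5. The boundary term

### 5.a The wave trace

Let $w_M(t)=\sum_j\cos(t\sqrt{\lambda_j})$ be the Dirichlet wave trace of a Riemannian disc as in Section 4. We use two standard facts about this distribution.

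**(W1) The Poisson relation** ([AM77], [GM79a], [MS78]). *The singular support of $w_M$ in $(0,L)$ is contained in $\overline{\Lambda(M)}$.*

The closed gliding rays that occur for $\kappa>0$ have lengths $L,2L,\dots$, so they play no role in this interval.

**(W2) The leading singularity of a clean family.** *Let $\kappa>0$, and let $\ell<L$ be an isolated point of $\overline{\Lambda(M)}$. Suppose that all closed trajectories of length $\ell$ have $q\ge1$ reflections. Suppose also that the corresponding fixed points of the $q$-th power of the billiard map form finitely many circles $Z$, along which the fixed vectors of its differential are exactly the tangent vectors of $Z$. Then, near $\ell$,*
$$
w_M(t)=\operatorname{Re}\sum_Zc_Z\,(t-\ell+i0)^{-3/2}+\text{terms of lower order},\qquad c_Z\neq0.\tag{5.1}
$$
*Up to a universal factor, $c_Z$ is the product of $(-1)^q$, a Maslov factor of modulus one, and the canonical volume of the family. In particular, it is invariant under isometries.*

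This is the clean trace formula of Duistermaat and Guillemin [DG75, Theorem 4.5], applied to the parametrix for transversally reflected rays of Guillemin and Melrose [GM79a]. See [GM79b] and [HZ12] for its use with one-parameter families. We need (W2) only for round discs.

### 5.b Comparison with the round disc

Let $B$ be a round disc with $\kappa_0>0$ and boundary length $L$, and put $I_0=L\kappa_0^{2/3}$. Let $\ell_q$ be the perimeter of its inscribed regular $q$-gon. Proposition 4.3, applied to $B$, gives
$$
\ell_q=L-\frac{I_0^3}{24q^2}+O(q^{-4}),\qquad \ell_{q+1}-\ell_q=\frac{I_0^3}{12q^3}+O(q^{-4}).\tag{5.2}
$$

**Lemma 5.1.** *If $S$ is thin, then there are infinitely many $q$ such that neither $\ell_q$ nor $\ell_{q+1}$ belongs to $S$.*

*Proof.* For large $Q$, the numbers $\ell_q$ with $Q\le q\le2Q$ are more than $cQ^{-3}$ apart, for some $c>0$. Taking $\alpha=1/6$, we can cover $S$ by $O(Q^{1/2})$ intervals of length $cQ^{-3}$. Each contains at most one of these numbers. So only $O(Q^{1/2})$ of the $Q$ consecutive pairs meet $S$. ∎

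**Lemma 5.2.** *If $q$ is large and $\ell_q\notin\overline{\Lambda''(B)}$, then $w_B$ is singular at $\ell_q$.*

*Proof.* Every closed trajectory of $B$ with length sufficiently close to $\ell_q$ has a chord shorter than $\delta$. By Proposition 4.3 and the disjointness of the intervals (4.4), it goes around once and has $q$ reflections. By (A.2) its chords are congruent, so it is a regular $q$-gon. Thus $\ell_q$ is isolated in $\overline{\Lambda(B)}$, and the fixed points in (W2) form two circles, one for each orientation.

In the coordinates of (A.2), the differential of the $q$-th power of the billiard map on the first circle is
$$
\begin{pmatrix}1&2q\beta'(\vartheta)\\0&1\end{pmatrix},\qquad\beta'(\vartheta)>0 .
$$
Its fixed vectors are the tangent vectors of the circle. Reflection of $B$ in a diameter interchanges the two circles. Therefore (W2) applies, and the two nonzero coefficients in (5.1) are equal. They cannot cancel. ∎

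**Proposition 5.3.** *Let $M$ have the Dirichlet spectrum of $B$, and suppose that $\kappa$ has no zeros. Then $\kappa>0$ and $T(M)\ge T(B)$.*

*Proof.* By Lemma 2.1, $M$ is a disc with boundary length $L$. The set
$$S=\overline{\Lambda''(M)}\cup\overline{\Lambda''(B)}$$
is thin by Proposition 4.1. Let $q$ be large with $\ell_q\notin S$. By Lemma 5.2, $w_M=w_B$ is singular at $\ell_q$. So (W1) gives
$$
\ell_q\in\overline{\Lambda'(M)} .
$$
Such $q$ exist by Lemma 5.1. In view of (4.2), it follows that $\kappa>0$.

By (4.4) and (5.2), for each such $q$ there is an integer $p=p(q)\ge q_0$ with
$$
\frac{I^3}{p^2}-\frac{I_0^3}{q^2}=O(p^{-4}+q^{-4}).
$$
Our choice of $q_0$ makes $L-\ell_q$ comparable to $p^{-2}$. It is also comparable to $q^{-2}$, so $p$ and $q$ are comparable. Hence
$$
p(q)=\tau q+O(q^{-1}),\qquad\tau=(I/I_0)^{3/2}.\tag{5.3}
$$

By Lemma 5.1, there are infinitely many $q$ for which (5.3) holds at both $q$ and $q+1$. Along these, the integers $p(q+1)-p(q)$ converge to $\tau$. Thus $\tau$ is a positive integer, and $I\ge I_0$.

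Finally, Hölder's inequality gives $I\le T(M)^{2/3}L^{1/3}$. Consequently
$$
T(M)\ge I^{3/2}L^{-1/2}\ge I_0^{3/2}L^{-1/2}=L\kappa_0=T(B).\qquad∎
$$

For the unknown surface $M$, only the inclusion (W1) was used. This is why cancellations in its wave trace do not matter.

## 6. Synthesis

Theorems 1.1 and 1.3 are contained in the following more precise statement.

**Theorem 6.1.** *Let $B$ be a round disc, and let $M$ be a compact connected Riemannian manifold with smooth boundary and the same Dirichlet spectrum. Then $M$ is a two-dimensional disc, and*
$$
T(M)\le T(B),\tag{6.1}
$$
*with equality if and only if $M$ is isometric to $B$. Equality holds in each of the following cases:*

*(a) $\kappa_0>0$, and the geodesic curvature of $\partial M$ has no zeros;*

*(b) the Neumann Laplacians of $M$ and $B$ have the same determinant.*

*Proof.* By Lemma 2.1, $M$ is a disc with the area and boundary length of $B$. The Dirichlet determinants agree, so Proposition 2.2 gives
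$$
E(M)-E(B)=3\,\big(T(B)-T(M)\big).\tag{6.2}
$$
By Proposition 3.2, the left side is nonnegative and vanishes exactly when $M$ is isometric to $B$. This proves (6.1) and the characterization of equality.

In case (a), Proposition 5.3 gives the opposite inequality to (6.1). In case (b), the second formula in (2.3) gives
$$E(M)-E(B)=-3\,\big(T(B)-T(M)\big),$$
so both sides of (6.2) vanish. ∎

*Proof of Corollary 1.2.* The eigenvalues are the Dirichlet eigenvalues of the metric $\varrho|dz|^2$. Its boundary has geodesic curvature $\frac12\varrho^{-3/2}(\partial_r\varrho+2\varrho)$. Theorem 6.1 provides an isometry onto the flat unit disc. This isometry is a conformal or anticonformal self-map of $D$, so $\varrho=|m'|^2$ for a Möbius automorphism $m$. ∎

**Corollary 6.2.** *Let $g_u$, $0\le u\le1$, be Dirichlet isospectral smooth metrics on $\overline D$, depending continuously on $u$ in the $C^1$ topology. If $g_0$ is the metric of a round disc with $\kappa_0>0$, then every $g_u$ is isometric to $g_0$.*

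*Proof.* The geodesic curvature depends continuously on $u$. By Theorem 6.1, the set of $u$ for which $g_u$ is isometric to $g_0$ equals $\{u:T(g_u)=T(g_0)\}$, so it is closed. It is open by case (a), since strict convexity of the boundary is an open condition. ∎

## Appendix. Round discs

In polar coordinates, the round disc of curvature $K$ and radius $R$ has the metric $dr^2+j(r)^2d\theta^2$, $r\le R$, where
$$j''+Kj=0,\qquad j(0)=0,\qquad j'(0)=1.$$
Thus $L=2\pi j(R)$ and $\kappa_0=j'(R)/j(R)$. From $(j')^2+Kj^2=1$ and the Gauss–Bonnet formula $KA+2\pi j'(R)=2\pi$, or directly when $K=0$, one obtains
$$
L^2=4\pi A-KA^2.\tag{A.1}
$$
So $A$ and $L$ determine $K$. They then determine $R$, because the area increases strictly with the radius.

Now let $\kappa_0>0$. Suppose a chord leaves the boundary at an angle $\vartheta\in(0,\pi/2)$ and subtends the angle $2\beta$ at the center. The center, an endpoint and the midpoint of the chord form a right triangle with hypotenuse $R$ and angles $\beta$ and $\pi/2-\vartheta$. In all three geometries this gives $j'(R)=\cot\beta\,\tan\vartheta$. The billiard map is therefore
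$$
(\theta,\vartheta)\longmapsto(\theta+2\beta(\vartheta),\,\vartheta),\qquad
\beta(\vartheta)=\arctan\frac{\tan\vartheta}{j'(R)},\qquad\beta'(\vartheta)>0.\tag{A.2}
$$
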